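\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calX}{\mathcal{X}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[A testing criterion on products of $L^2$]
{A testing criterion for bilinear multipliers and multilinear oscillatory integrals on products of $L^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

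\begin{abstract}
We show that the norm of a multilinear oscillatory integral on a product of $L^2$ spaces is determined, up to a factor $\lambda^\epsilon$, by testing on a finite dimensional family of chirps. The phase is any smooth function, and the dimensions and the number of functions are arbitrary. This gives a necessary and sufficient condition, up to an arbitrarily small loss of order, for an individual oscillating bilinear multiplier of $S_{0,0}$-type to map $L^2\times L^2$ to $L^2$ or to $(L^2,\ell^1)$. We also show that, for decay rates up to $1$, oscillatory estimates are equivalent to sublevel set estimates, with the same loss.
\end{abstract}

\maketitle

\section{Introduction}

A bounded function $\sigma$ of $\xi=(\xi_1,\xi_2)\in\R^n\times\R^n$ gives rise to the bilinear Fourier multiplier operator
\[
T_\sigma(f_1,f_2)(x)=\frac1{(2\pi)^{2n}}\int_{\R^{2n}}e^{ix\cdot(\xi_1+\xi_2)}\sigma(\xi)\widehat{f_1}(\xi_1)\widehat{f_2}(\xi_2)\,d\xi
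\]
and to the trilinear form
\[
\Lambda_\sigma(F_0,F_1,F_2)=\int_{\R^{2n}}\sigma(\xi)F_0(\xi_1+\xi_2)F_1(\xi_1)F_2(\xi_2)\,d\xi .
\]
We write $T_\sigma:L^2\times L^2\to Y$ if $\|T_\sigma(f_1,f_2)\|_Y\le C\|f_1\|_{L^2}\|f_2\|_{L^2}$ for Schwartz functions. For $Y=L^2$ this means that $\Lambda_\sigma$ is bounded on $L^2\times L^2\times L^2$. We write $\sigma\in BS^m_{0,0}$ if $\sigma$ and all its derivatives are $O(\langle\xi\rangle^m)$.

Plancherel's theorem decides the $L^2$ boundedness of every linear multiplier. In the bilinear case no comparable criterion is known. The Calder\'on--Vaillancourt theorem fails for bilinear operators (B\'enyi--Torres \cite{BT}), and the critical order of the classes $BS^m_{0,0}$ on $L^2\times L^2$ is $-n/2$ (Miyachi--Tomita \cite{MT}). Grafakos--He--Slav\'ikov\'a \cite{GHS} gave a sufficient condition in terms of integrability. Kato--Miyachi--Tomita \cite{KMT} then settled the question for classes defined by size. For a weight $V$ that is constant on unit cubes, they proved that all symbols with derivatives $O(V)$ give bounded operators exactly when
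\begin{equation}\label{KMTineq}
\sum_{k_1,k_2\in\Z^n}V(k_1,k_2)A(k_1+k_2)B(k_1)C(k_2)\lesssim\|A\|_{\ell^2}\|B\|_{\ell^2}\|C\|_{\ell^2}.
\end{equation}
In that case the operators map into the amalgam space $(L^2,\ell^1)$, which is contained in $L^1\cap L^2$.

The condition \eqref{KMTineq} takes no account of oscillation. An individual symbol $e^{i\phi}a$ may be bounded at an order well above $-n/2$. The aim of this paper is to decide when this happens, with no nondegeneracy assumption on $\phi$. The answer uses the following test functions.

\begin{defn}
A subset of $\R^n$ is \emph{semialgebraic of complexity at most $D$} if it is a Boolean combination of at most $D$ sets $\{P>0\}$, where the $P$ are real polynomials of degree at most $D$. The complexity of a function is that of its graph. A \emph{chirp} of complexity at most $D$ is a function
\[
c=|E|^{-1/2}\,\one_E\,e^{i\psi},\qquad 0<|E|<\infty,
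\]
where $E$ and $\psi:E\to\R$ are semialgebraic of complexity at most $D$. For a multilinear form $\Lambda$, we denote by $[\Lambda]_D$ the supremum of $|\Lambda(c_1,\dots,c_J)|$ over all such chirps.
\end{defn}

For fixed $D$ the chirps depend on finitely many real parameters. Our first main theorem is the following.

\begin{thm}\label{main1}
Let $m\le0$ and $\sigma=e^{i\phi}a$, where $\phi$ is real and
\begin{equation}\label{symb}
|\partial^\alpha\phi(\xi)|\le C_\alpha\langle\xi\rangle^{1-|\alpha|},\qquad
|\partial^\alpha a(\xi)|\le C_\alpha\langle\xi\rangle^{m-|\alpha|}
\end{equation}
for all $\alpha$, so that $\sigma\in BS^m_{0,0}$. Put $\sigma_\epsilon=\langle\xi\rangle^{-\epsilon}\sigma$. Then the following are equivalent.
\begin{enumerate}
\item $T_{\sigma_\epsilon}:L^2\times L^2\to(L^2,\ell^1)$ for every $\epsilon>0$.
\item $T_{\sigma_\epsilon}:L^2\times L^2\to L^2$ for every $\epsilon>0$.
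\item $[\Lambda_{\sigma_\epsilon}]_D<\infty$ for every $\epsilon>0$ and every $D$.
\end{enumerate}
\end{thm}

For homogeneous phases the criterion leads to a formula in which no oscillation remains. Let $\phi\in C^\infty(\R^{2n}\setminus\{0\})$ be real and homogeneous of degree $1$. Let $m(\phi)$ be the supremum of those $m\le0$ for which $T_{e^{i\phi}a}:L^2\times L^2\to(L^2,\ell^1)$ whenever $a$ satisfies \eqref{symb} and vanishes near $0$. Let $\gamma(\phi)$ be the supremum of those $\gamma$ with the following property. For every $D$, all $E_j,\psi_j$ defining chirps of complexity at most $D$, and $0<\delta\le1$, the set of $\xi$ such that
\begin{gather*}
1\le|\xi|\le2,\qquad \xi_1+\xi_2\in E_0,\quad \xi_1\in E_1,\quad \xi_2\in E_2,\\
|\phi(\xi)-\psi_0(\xi_1+\xi_2)-\psi_1(\xi_1)-\psi_2(\xi_2)|\le\delta
\end{gather*}
has measure at most $C_D\,\delta^\gamma(|E_0||E_1||E_2|)^{1/2}$.

\begin{thm}\label{main2}
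We have $\min\{m(\phi)+n/2,\,1\}=\gamma(\phi)$. If $n\le4$, then
\[
m(\phi)=-\frac n2+\gamma(\phi).
\]
\end{thm}

Both theorems come from a general result. Let $\calX\subset\R^N$ be open, let $\phi\in C^\infty(\calX)$ be real, let $a\in C_c^\infty(\calX)$, and let $\pi_j:\calX\to\R^{\nu_j}$, $1\le j\le J$, be smooth maps such that $\pi=(\pi_1,\dots,\pi_J)$ is an injective immersion. Put
\begin{equation}\label{form}
\Lambda_\lambda(f_1,\dots,f_J)=\int e^{i\lambda\phi(x)}a(x)\prod_{j=1}^Jf_j(\pi_j(x))\,dx .
\end{equation}

\begin{thm}\label{main3}
For $\epsilon>0$ and $M\ge1$ there are $C$ and $D$ such that
\[
|\Lambda_\lambda(f_1,\dots,f_J)|\le C\big(\lambda^\epsilon[\Lambda_\lambda]_D+\lambda^{-M}\big)\prod_{j=1}^J\|f_j\|_{L^2}
\]
for all $\lambda\ge1$ and all $f_j\in L^2$ with $\supp\widehat{f_j}\subset\{|\xi|\le\lambda^M\}$. The number $D$ depends only on $\epsilon$, $M$ and the dimensions. The constant $C$ is uniform when $\phi$ and $a$ range over bounded subsets of $C^\infty(\calX)$ and $C_c^\infty(\calX)$.
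\end{thm}

In this generality the form need not be bounded on all of $L^2$, which explains the condition on $\widehat{f_j}$. The condition can be dropped when $\pi$ is the identity, since the Fourier transform of $e^{i\lambda\phi}a$ is negligible for $|\xi|\ge\lambda^2$. This case covers the localized dyadic pieces of multilinear Fourier integral operators with $x$-dependent phases. It can also be dropped for the convolution form $\pi(\xi)=(\xi_1+\xi_2,\xi_1,\xi_2)$; see Proposition \ref{single}.

The study of \eqref{form} in general was begun by Christ--Li--Tao--Thiele \cite{CLTT}, and the optimal decay for degenerate phases has been known mainly for functions of one variable. For $J=2$ and $\nu_1=\nu_2=1$ it was found by Phong--Stein \cite{PS}; see \cite{PSS} for a multilinear version. For $J=2$ in higher dimensions there are results for particular classes of phases, for example \cite{GPT,LT,Xu}. For the convolution form with $n=1$, the sharp $L^2$ decay is due to Li \cite{Li}, Xiao \cite{Xiao} and Deng--Shi--Yan \cite{DSY}. For $n\ge2$, power decay was obtained by Christ--Oliveira e Silva \cite{CO} and Niepla--O'Neill--Zeng \cite{NOZ}, and the sharp result for degenerate phases is raised as a problem in \cite{Xiao}.

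Theorem \ref{main3} may be viewed as a counterpart, for arbitrary phases, of Lieb's theorem that Gaussian kernels have Gaussian maximizers \cite{Lieb}. It does not decide endpoint cases, and it gives the exponent by a testing condition and not by a Newton polyhedron.

Our proof is by polynomial partitioning in phase space, and it applies to every Schwartz kernel that is holonomic in the sense of Bernstein \cite{Be}. Such a kernel in $\nu$ variables is concentrated near a set of dimension $\nu$ in $\R^{2\nu}$. This is exactly the dimension at which cutting each function into cells of equal energy loses only a constant. The part near the walls is moved by a polynomial canonical transformation into a box of smaller volume, and the argument is repeated. The partitioning method is due to Guth--Katz \cite{GK}. We use it with bounded degree as in Solymosi--Tao \cite{ST}, and with thickened walls as in Guth \cite{Gu}. The idea of testing on canonical images of a unit cube is that of Fefferman and Phong \cite{Fe}.

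The paper is organized as follows. Section \ref{secprelim} contains facts on semialgebraic sets and wave packets. In Section \ref{secholo} we study holonomic functions and chirps. The main theorems are proved in Section \ref{secmain}, and their sharpness is discussed in Section \ref{secsharp}.

\section{Preliminaries}\label{secprelim}

\subsection{Basic notations}

We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2$, and $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$. We put
\[
\|f\|_{(L^2,\ell^1)}=\sum_{k\in\Z^n}\|f\|_{L^2(k+[0,1)^n)},\qquad
\|f\|_{\calS_k}=\sum_{|\alpha|+|\beta|\le k}\|y^\alpha\partial^\beta f\|.
\]
The closed $r$-neighborhood of a set $X$ is $\calN_r(X)$, and the real zero set of a polynomial $q$ is $Z(q)$. The notation $A\lesssim B$ means $A\le CB$. A quantity is $O(R^{-\infty})$ if it is at most $C_MR^{-M}$ for every $M$.

\subsection{Semialgebraic sets}

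We use the Tarski--Seidenberg theorem, the $C^p$ cell decomposition, and the inequality $\dim(\overline S\setminus S)<\dim S$; see \cite{BCR,vdD}. These results are uniform in families. Thus the number and complexity of the sets they produce are bounded in terms of the dimensions, of $p$, and of the complexity of the data. The word ``bounded'', applied to a number of pieces, a degree or a complexity, is used in this sense. Such bounds never depend on the coefficients of the polynomials.

We need three further known results.

\smallskip
(A) (\cite{GK,Gu}.) If $0\le W\in L^1(\R^N)$ and $D\ge1$, there is a polynomial $q\ne0$ of degree at most $D$ such that $\int_OW\le C_ND^{-N}\int W$ for each connected component $O$ of $\R^N\setminus Z(q)$.

\smallskip
(B) (\cite{BB}, \cite[Theorem A.2]{ST}, applied to a variety containing $Y$.) If $Y\subset\R^N$ is semialgebraic of dimension at most $k$ and complexity at most $d$, and $\deg q\le D$, then $Y$ meets at most $C_{N,d}D^k$ connected components of $\R^N\setminus Z(q)$.

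\smallskip
(C) (\cite[Theorem 1.1]{BGZZ}.) If a bounded set $E\subset\R^N$ and $\Theta:E\to\R$ are semialgebraic of complexity at most $d$, then
\[
\Big|\int_Ee^{i\Theta}\Big|\le C_{N,d}\sup_{t\in\R}|\{x\in E:|\Theta(x)-t|\le1\}|.
\]
In \cite{BGZZ}, $E$ is the unit cube and $\Theta$ is bounded. To get the version above, restrict to the set where $|\Theta|$ is less than a large constant, rescale, put $\Theta=Tx_1$ on the rest of the cube, and let $T\to\infty$.

\smallskip
The next three lemmas are of a standard type.

\begin{lem}\label{deriv}
Let $h$ be of class $C^{p+1}$ on an open ball of radius $r$, and suppose that no partial derivative of order between $1$ and $p+1$ changes sign. Then $|\partial^\alpha h|\lesssim r^{-|\alpha|}\sup|h|$ on the concentric ball of radius $r/2$ for $|\alpha|\le p$.
\end{lem}

\begin{proof}
If $g$ is convex or concave on $[-s,s]$, then $|g'(0)|\le2s^{-1}\sup|g|$. Apply this successively to the derivatives of $h$ along coordinate lines, with $s=r/(4p)$.
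\end{proof}

\begin{lem}\label{thin}
Let $X\subset\R^N$ be compact and semialgebraic, and let $k<N$. Suppose that no projection of $X$ to a coordinate $(k+1)$-plane contains a closed ball of radius $r$. Then $X\subset\calN_{Cr}(Y)$ for a semialgebraic $Y$ with $\dim Y\le k$. Here $C$ and the complexity of $Y$ are bounded.
\end{lem}

\begin{proof}
Suppose $l=\dim X>k$. It suffices to find a compact $Y\subset X$ of dimension less than $l$ with $X\subset\calN_{Cr}(Y)$, and then to repeat. Apart from a set of lower dimension, $X$ is a union of boundedly many $C^1$ cells $S$ of dimension $l$ with the following property: for some coordinate projection $\mathrm{pr}$ to $\R^l$, the restriction of $\mathrm{pr}$ to each tangent space of $S$ has an inverse of norm at most $C_N$. Let $Y$ be the closure of the union of the lower dimensional set and the sets $\overline S\setminus S$.

Suppose $z\in S$ and $\dist(z,Y)>C_Nr$. Then each segment of length $r$ starting at $\mathrm{pr}(z)$ lifts to $S$, because the lift is $C_N$-Lipschitz and cannot reach $\overline S\setminus S$. Hence $\mathrm{pr}(X)$ contains a ball of radius $r$, contrary to the assumption.
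\end{proof}

\begin{lem}\label{cover}
Let $Z\subset\R^N$ be semialgebraic with $\dim Z<N$, let $0<\theta\le1/6$, and let $\rho>0$ be small. Put $\rho_l=\rho^{\theta^{N-l}}$. Then $\calN_\rho(Z)\cap[-1,1]^N$ is covered by the members of families $\calP_1,\dots,\calP_N$ with the following properties, in which $\eta=\rho_l^\theta$. We have $\#\calP_l\le C\eta^{-6N}$, and each member of $\calP_l$ has the form
\begin{equation}\label{piece}
w^0+\{w:\ |w|\le C\eta^6,\ |w_l-h(w_1,\dots,w_{l-1})|\le C\rho_l/\eta\},
\end{equation}
where $|w^0|\le C$ and $h$ is a polynomial of degree at most $1/\theta$ with $h(0)=0$ and $|\partial^\alpha h(0)|\le C\eta^{-|\alpha|}$. The constant $C$ depends only on $N$, $\theta$ and the complexity of $Z$.
\end{lem}

It is essential below that the exponents in this lemma do not depend on the complexity of $Z$.

\begin{proof}
We use induction on $N$; for $N=0$ the set $Z$ is empty. We may assume $Z\subset[-2,2]^N$. Write $w=(w',w_N)$, $\eta=\rho^\theta$ and $p=\lceil1/\theta\rceil$. By cell decomposition there is a closed semialgebraic $Z'\subset\R^{N-1}$ of dimension less than $N-1$ such that, over each component of its complement, $Z$ consists of boundedly many graphs $w_N=H(w')$ with $H$ as in Lemma \ref{deriv}.

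The points with $w'\in\calN_\eta(Z')$ are covered by the induction hypothesis, applied to $Z'$ with $\eta$ in place of $\rho$. We multiply each resulting piece of level $l$ by intervals of length $\rho_l^{6\theta}$ covering $[-1,1]$. This gives $\calP_1,\dots,\calP_{N-1}$.

Every remaining point is within $\rho\le\eta^6$ of a point of $Z$ whose projection has distance at least $\eta/2$ from $Z'$. Divide $[-2,2]^N$ into cubes of side about $\eta^6$. For each cube, and each graph that meets it at such a point, choose one such point $w^0$. By Lemma \ref{deriv}, $|\partial^\alpha H|\lesssim\eta^{-|\alpha|}$ within distance $\eta/4$ of $(w^0)'$. Let $h$ be the Taylor polynomial of degree $p-1$ of $H((w^0)'+\cdot)-w^0_N$. At distance $O(\eta^6)$ the Taylor remainder is $O(\eta^{5p})=O(\rho)$, and $H$ has Lipschitz constant $O(1/\eta)$. Hence the sets \eqref{piece} with $l=N$ cover the remaining points.
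\end{proof}

\subsection{Wave packets}

Let $\varphi(t)=\pi^{-\nu/4}e^{-|t|^2/2}$ on $\R^\nu$. For $z=(y,\xi)\in\R^{2\nu}$ put $\tau_zf(t)=e^{i\xi\cdot t}f(t-y)$, $\varphi_z=\tau_z\varphi$, and
\[
Vf(z)=(2\pi)^{-\nu/2}\langle f,\varphi_z\rangle .
\]
Then $V$ is an isometry from $L^2(\R^\nu)$ into $L^2(\R^{2\nu})$, we have $|V\tau_zf|=|Vf(\cdot-z)|$, and
\begin{equation}\label{moment}
\|\langle z\rangle^kVf\|\le C_k\|f\|_{\calS_k};
\end{equation}
see \cite{Fo}. We call the plane of the variables $(y_i,\xi_i)$ the $i$-th phase plane. For $\Omega\subset\R^{2\nu}$ let
\[
\calH(\Omega)=\{V^*F:\ \|F\|\le1,\ F=0\text{ outside }\Omega\}.
\]

We call the following unitary operators \emph{elementary}: multiplication by $e^{iP}$ with $P$ a real polynomial, a translation, a normalized dilation of one variable, and a fractional Fourier transform $e^{it(\partial_i^2-y_i^2)/2}$. The last one maps $\varphi_z$ to a unimodular multiple of $\varphi_{z'}$, where $z'$ is obtained from $z$ by a rotation of the $i$-th phase plane.

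For $R\ge2$ let $\calU(D,R)$ be the set of products of at most $D$ elementary operators in which $\deg P\le D$ and in which the coefficients of $P$, the translations, the dilation factors and their reciprocals are at most $R^D$ in absolute value. This set is closed under inverses. For $U\in\calU(D,R)$ we have
\begin{equation}\label{USk}
\|Uf\|_{\calS_k}\le R^C\|f\|_{\calS_C},\qquad C=C(\nu,D,k).
\end{equation}
We say that $U$ \emph{carries} $\Omega$ into $\Omega'$ if every element of $U\calH(\Omega)$ is within $O(R^{-\infty})$ of $\calH(\Omega')$.

\begin{lem}\label{egorov}
Let $L$ be a fixed positive power of $R$, let $|\Omega|\le R^C$, and let $A\ge1$.
\begin{enumerate}
\item Let $P$ be a real polynomial of bounded degree such that $|\partial^\alpha P(y)|\le A$ for $|\alpha|\ge2$ and $(y,\xi)\in\Omega$. Then $e^{iP}$ carries $\Omega$ into $\calN_{AL}(\chi(\Omega))$, where $\chi(y,\xi)=(y,\xi+\nabla P(y))$.
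\item The same holds for the dilation corresponding to the map $\chi$ that replaces $(y_i,\xi_i)$ by $(y_i/A,A\xi_i)$.
\end{enumerate}
\end{lem}

\begin{proof}
In both cases $U\varphi_z=\tau_{\chi(z)}g_z$ for $z\in\Omega$, with $\|g_z\|_{\calS_k}\le C_kA^k$. In (1) this is seen by expanding $P$ about $y$. By \eqref{moment}, the $L^2$ norm of $VU\varphi_z$ outside $\calN_{AL}(\chi(\Omega))$ is $O(L^{-k})$ for every $k$. Now integrate against $F(z)$ and use $\|F\|_{L^1}\le|\Omega|^{1/2}$.
\end{proof}

\section{Holonomic functions and chirps}\label{secholo}

\begin{defn}
Let $\calD_k$ be the span of the operators $y^\alpha\partial^\beta$ with $|\alpha|+|\beta|\le k$. A function $K\in\calS(\R^\nu)$ is \emph{holonomic of degree at most $d$} if $\dim\calD_kK\le d(k+1)^\nu$ for all $k\ge0$.
\end{defn}

The following properties go back to Bernstein \cite{Be}. We include the proof because we need uniform bounds.

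\begin{prop}\label{closure}
\begin{enumerate}
\item If $q$ and $P$ are complex polynomials of bounded degree and $qe^P\in\calS$, then $qe^P$ is holonomic of bounded degree.
\item If $K$ is holonomic of degree at most $d$, then so are $UK$ for $U\in\calU(D,R)$, $\int K\,dy_\nu$, and $\int K\overline{\varphi_\zeta(y_\nu)}\,dy_\nu$ for $\zeta\in\R^2$, with $d$ replaced by $C(\nu,d,D)$.
\end{enumerate}
\end{prop}

\begin{proof}
If $\deg P\le D$, then $\calD_k(e^PK)\subset e^P\calD_{Dk}K$. Conjugation by the other elementary operators preserves $\calD_k$. This proves (1) and reduces (2) to the operator $IK=\int K\,dy_\nu$.

Put $M_k=\calD_kK$ and $M_{-1}=0$. The operator $\partial_\nu$ is injective on $\calS$, and $I$ vanishes on $\partial_\nu M_{k-1}\subset M_k$. Hence $\dim IM_k\le\dim M_k-\dim M_{k-1}$. The left side increases with $k$, so summing from $k$ to $2k$ gives
\[
(k+1)\dim IM_k\le\dim M_{2k}\le2^\nu d(k+1)^\nu .
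\]
Since $\calD_k(IK)\subset IM_k$, the claim follows.
\end{proof}

\begin{prop}\label{support}
Let $K\in\calS(\R^\nu)$, $\nu\ge1$, be holonomic of degree at most $d$. Let $\Omega\subset\R^{2\nu}$ be a compact box and let $L\ge1$. Then there is a semialgebraic set $Y$ of dimension at most $\nu$ and complexity at most $C(\nu,d)$ such that, for every $M$,
\[
|VK(z)|\le C(\nu,d,M)L^{-M}\|K\|\qquad\text{if }z\in\Omega\text{ and }\dist(z,Y)\ge L.
\]
\end{prop}

\begin{proof}
Let $I$ be a set of $\nu+1$ of the $2\nu$ coordinates. The polynomials of degree at most $k$ in these coordinates form a space of dimension $\binom{k+\nu+1}{\nu+1}$, which exceeds $d(k+1)^\nu$ for some $k=k(\nu,d)$. Hence there is such a polynomial $q_I\ne0$ with $q_I(y,-i\partial)K=0$, the derivatives being placed on the right. Let $X$ be the set of $z\in\Omega$ such that
\begin{equation}\label{nonell}
|q_I(z)|\le L\max_{|\alpha|\ge1}|\partial^\alpha q_I(z)|
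\end{equation}
for all $I$.

Suppose that \eqref{nonell} fails for some $I$. The function $K_z=\tau_z^{-1}K$ is annihilated by the operator with symbol $q_I(z+\cdot)$. Dividing by $q_I(z)$, we get $K_z=EK_z$, where $E\in\calD_k$ has coefficients at most $1/L$. Therefore
\[
|\langle K,\varphi_z\rangle|=|\langle K_z,(E^*)^M\varphi\rangle|\lesssim L^{-M}\|K\|.
\]

On a closed ball of radius $r\ge1$ in $\R^I$ we have $|\partial^\alpha q_I|\le Cr^{-1}\max|q_I|$ for $|\alpha|\ge1$. If $r>CL$, then \eqref{nonell} fails where the maximum is attained. Thus Lemma \ref{thin} applies and gives $X\subset\calN_{C'L}(Y)$ with $\dim Y\le\nu$. Finally replace $L$ by $L/(2C')$; for $L\le2C'$ there is nothing to prove.
\end{proof}

The test functions that arise in our argument are $U\varphi$ with $U\in\calU(D,R)$. We next show that chirps can be used in their place. For $u\in\calS(\R^\nu)$ let $[u]_D$ be the supremum of $|\langle u,c\rangle|$ over chirps of complexity at most $D$, and put $\|u\|_*=\|u\|_{L^1}+\|u\|_{L^\infty}$.

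\begin{lem}\label{fourier}
Let $\calF_\nu$ be the Fourier transform in the last variable. For all $D$ and $p$ there is $D'$ such that
\[
[\calF_\nu^{\pm1}u]_D\lesssim L^2[u]_{D'}+L^{-p}\|u\|_*\qquad(L\ge2).
\]
\end{lem}

\begin{proof}
If $b\ge0$ and $\psi$ are semialgebraic of bounded complexity and $0<\delta\le1/2$, then
\begin{equation}\label{layer}
|\langle u,be^{i\psi}\rangle|\lesssim\|b\|\big(\log(1/\delta)[u]_{D'}+\delta\|u\|_*\big).
\end{equation}
Indeed, let $\|b\|=1$. The parts of $b$ where $b\le\delta$ and $b>1/\delta$ have norm at most $\delta$ in $L^\infty$ and in $L^1$ respectively. The rest is $\int_0^{1/\delta}\one_{E_t}\,dt$, where $E_t=\{\max(t,\delta)<b\le1/\delta\}$ and $|E_t|^{1/2}\le1/\max(t,\delta)$.

We must estimate $\langle u,\calF_\nu(\one_Ee^{i\psi})\rangle$; the inverse transform differs by a reflection. Write $y=(y',s)$. By a limiting argument we may assume that $\psi$ is bounded. By cell decomposition we may assume that each nonempty fiber $I=\{s:(y',s)\in E\}$ is a bounded open interval on which $\psi''=\partial_s^2\psi$ is continuous, monotone and of one sign. Put $\Theta(s)=\psi(y',s)-s\xi$. Let $S=S(y',\xi)$ be the supremum of the lengths of the subintervals of $I$ on which $\Theta$ varies by at most $1$. We claim that
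\begin{equation}\label{SL2}
\int S(y',\xi)^2\,d\xi\lesssim|I|,\qquad\text{and hence}\qquad\|S\|\lesssim|E|^{1/2}.
\end{equation}
By symmetry we may assume that $\psi''$ is nonnegative and nondecreasing. If $S>\ell$, there is an interval of length $\ell$ on whose middle half $|\Theta'|\le4/\ell$, by convexity. At its midpoint $\psi''\le32/\ell^2$. Hence $\xi$ is within $4/\ell$ of $\psi'(I_\ell)$, where $I_\ell$ is the interval $\{\psi''\le32/\ell^2\}$. It follows that
\[
\int S^2\,d\xi\le\int_0^{|I|}2\ell\Big(\frac8\ell+\int_{I_\ell}\psi''\,ds\Big)d\ell\le48|I|.
\]

Now divide $I$ into boundedly many intervals $I'$, depending semialgebraically on $(y',\xi)$, on each of which $\Theta$ is constant or strictly monotone. In the second case let $s(t)$, $t_0<t<t_1$, be the inverse function and let $w=|s'|$. We may arrange that $w$ is of class $C^{p+2}$ and that its derivatives up to that order do not change sign. Let $r(t)=\min(t-t_0,t_1-t)$. Since $w$ is monotone and its integral over a unit interval is at most $S$, we have $w\le S$ where $r\ge1$. By Lemma \ref{deriv}, $|w^{(k)}|\lesssim Sr^{-k}$ for $k\le p+1$ where $r\ge2$.

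Fix a piecewise polynomial function $\beta:\R\to[0,1]$ of class $C^{p+1}$ that vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$. Put $\zeta(t)=\beta((t-t_0)/L)\beta((t_1-t)/L)$. Integration by parts gives
\[
\Big|\int_{I'}e^{i\Theta}\zeta(\Theta)\,ds\Big|\le\int|(w\zeta)^{(p+1)}|\,dt\lesssim L^{-p}S .
\]
By \eqref{SL2}, these terms contribute $O(L^{-p}|E|^{1/2}\|u\|_*)$.

The remaining integral $\int_{I'}e^{i\Theta}(1-\zeta(\Theta))\,ds$ extends over at most two intervals of length $O(LS)$ with semialgebraic endpoints. The same is true, with $\zeta=0$, when $\Theta$ is constant. Parametrize each of these intervals affinely by $t\in(0,1)$. The integral over it becomes $\int_0^1b_te^{i\psi_t}dt$, where $b_t$ and $\psi_t$ are semialgebraic functions of $(y',\xi)$ of bounded complexity and $0\le b_t\lesssim LS$. The lemma follows from \eqref{SL2} and from \eqref{layer} with $\delta=L^{-p-1}$.
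\end{proof}

\begin{prop}\label{tochirp}
For each $D$ there is $k=k(\nu,D)$ with the following property. For all $\epsilon>0$ and $M$ there is $D'$ such that
\[
|\langle u,U\varphi\rangle|\lesssim R^\epsilon[u]_{D'}+R^{-M}\|u\|_{\calS_k}\qquad(U\in\calU(D,R)).
\]
\end{prop}

\begin{proof}
Writing $\varphi=\int_0^\infty\one_{\{\varphi>t\}}dt$, we get $|\langle u,U\varphi\rangle|\lesssim[U^{-1}u]_C$. By Mehler's formula, a fractional Fourier transform is a product of boundedly many Fourier transforms, dilations and multiplications by quadratic exponentials, with bounded parameters. Translations, dilations and multiplications by $e^{iP}$ map chirps to chirps of bounded complexity. To each Fourier transform in $U^{-1}$ we apply Lemma \ref{fourier}, with $L$ a small power of $R$ and $p$ large. The norms $\|\cdot\|_*$ that occur are controlled by \eqref{USk}.
\end{proof}

\section{Main results}\label{secmain}

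\subsection{Key proposition}

Let $\nu=\nu_1+\dots+\nu_J$, where some $\nu_j$ may be $0$, and let $K\in\calS(\R^\nu)$. For $\Omega=\Omega_1\times\dots\times\Omega_J$ with $\Omega_j\subset\R^{2\nu_j}$ we put
\begin{align*}
\|K\|_\Omega&=\sup\{|\langle K,f_1\otimes\dots\otimes f_J\rangle|:\ f_j\in\calH(\Omega_j)\},\\
A_D(K)&=\sup\{|\langle K,U_1\varphi\otimes\dots\otimes U_J\varphi\rangle|:\ U_j\in\calU(D,R)\}.
\end{align*}
Both are seminorms bounded by $\|K\|$. The first is monotone and subadditive in each $\Omega_j$. The following proposition is the core of the paper.

\begin{prop}\label{key}
For all $\nu$, $d$ and $\epsilon>0$ there is $D$ such that
\[
\|K\|_{[-R,R]^{2\nu}}\lesssim R^\epsilon A_D(K)+O(R^{-\infty})\|K\|
\]
for all $R\ge2$ and all $K$ holonomic of degree at most $d$. The constants are independent of $R$ and $K$.
\end{prop}

In the proof we assume that $\|K\|\le1$, that $0<\epsilon<1$ and that $R$ is large, and we put $L=R^{\epsilon/4}$. A \emph{box with radii $R_i$} is the product of the squares $[-R_i,R_i]^2$ in the phase planes. We need two lemmas.

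\begin{lem}\label{walls}
Let $K$ be holonomic of degree at most $d$, let all $\nu_j\ge1$, let $\Omega$ be a box with radii at most $R$, and let $\epsilon_1>0$. Then there is $D_1=D_1(\nu,d,\epsilon_1)$ such that
\[
\|K\|_\Omega\lesssim R^{\epsilon_1}W+O(R^{-\infty}).
\]
Here $W$ is the supremum of $\|K\|_{\Omega'}$ over the sets $\Omega'$ obtained by replacing one factor $\Omega_j$ by $\Omega_j\cap\calN_L(Z(q))$, where $q\ne0$ and $\deg q\le D_1$.
\end{lem}

\begin{proof}
We have to estimate
\[
B(F_1,\dots,F_J)=\int VK(z)\prod_j\overline{F_j(z_j)}\,dz
\]
for $\|F_j\|\le1$ with $F_j=0$ outside $\Omega_j$. Let $B(v)$ be the supremum of its absolute value under the further condition that $F_1$ vanishes outside a set $S$ with $|\calN_1(S)|\le v$. Then $B(v)=\|K\|_\Omega$ for $v=CR^{2\nu}$, and $B(v)=0$ if $v$ is less than the volume of the unit ball.

By (A) there are polynomials $q_j\neq0$ of degree at most $D_1$ such that
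\[
\|F_j\one_{O_j}\|\le CD_1^{-\nu_j}
\]
for each component $O_j$ of $\R^{2\nu_j}\setminus Z(q_j)$. Taking for $q_1$ a product of two polynomials, we can also arrange that $|O_1\cap\calN_1(S)|\le CD_1^{-2}v\le v/D_1$. Put $O_j'=O_j\setminus\calN_L(Z(q_j))$. Removing from $F_1,\dots,F_J$ in turn their parts on $\calN_L(Z(q_j))$ changes $B$ by at most $JW$. What remains is
\[
\sum_{O_1,\dots,O_J}B(F_1\one_{O_1'},\dots,F_J\one_{O_J'}).
\]

Let $Y$ be the set of Proposition \ref{support}. If $\prod O_j$ does not meet $Y$, then $\prod O_j'$ has distance at least $L$ from $Y$. All such terms together are $O(R^{-\infty})$. The sets $\prod O_j$ are the components of the complement of $Z(\prod q_j(z_j))$. By (B), at most $C(\nu,d)D_1^\nu$ of them meet $Y$. Since $\calN_1(S\cap O_1')\subset O_1\cap\calN_1(S)$, each of the corresponding terms is at most $CD_1^{-\nu}B(v/D_1)$. The powers of $D_1$ cancel, and we obtain
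\[
B(v)\le C_0B(v/D_1)+JW+O(R^{-\infty}),
\]
where $C_0=C_0(\nu,d)$ does not depend on $D_1$. After at most $C(1+\log R/\log D_1)$ iterations the first term vanishes. If $D_1$ is large enough, the accumulated factor is $O(R^{\epsilon_1})$.
\end{proof}

The second lemma concerns a single factor $\R^{2\mu}$. It uses the familiar fact that a symplectic jet can be realized by a product of polynomial shears (compare \cite{Tu}).

\begin{lem}\label{straight}
Let $\Omega\subset\R^{2\mu}$ be a box with radii $R_i\in[R^\epsilon,R]$, let $q\ne0$ have degree at most $D_1$, and let $0<\theta\le1/6$. Put $\rho=R^{-\epsilon/2}$ and $\rho_l=\rho^{\theta^{2\mu-l}}$. Then $\Omega\cap\calN_L(Z(q))$ is covered by the members of families $\calP_1,\dots,\calP_{2\mu}$ such that
\begin{enumerate}
\item $\#\calP_l\lesssim\rho_l^{-12\mu\theta}$;
\item each member of $\calP_l$ is carried by some $U\in\calU(D_2,R)$ into a box obtained from $\Omega$ by multiplying one radius by $\rho_l^{1/5}$.
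\end{enumerate}
Here $D_2$ and the constants depend only on $\mu,\epsilon,\theta,D_1$.
\end{lem}

\begin{proof}
Order the planes so that $R_1\ge\dots\ge R_\mu$, and use the coordinates $w_{2i-1}=y_i/R_i$, $w_{2i}=\xi_i/R_i$. Since $L/R_i\le\rho$, Lemma \ref{cover} gives a covering with property (1).

Fix a piece \eqref{piece} with $\eta=\rho_l^\theta$, and let $w_l$ belong to the $k$-th plane. A translation of phase space moves $w^0$ to $0$. After a rotation of the $k$-th plane, if $l$ is odd, we may assume that $w_l=\xi_k/R_k$. Put
\[
r_i=\eta^4R_i\ge1,\qquad(u_i,v_i)=(y_i,\xi_i)/r_i .
\]
In these coordinates the piece is contained in
\begin{equation}\label{piece2}
\{|(u,v)|\le C\eta^2,\ |g|\le C\rho_l\eta^{-5}\},\qquad g=v_k-\widetilde h .
\end{equation}
Here $\widetilde h$ is a polynomial in $u_1,v_1,\dots,u_{k-1},v_{k-1},u_k$ without constant term, and its coefficients of degree $s$ are $O(\eta^{3s-4})$.

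\emph{Shears.} Put $\kappa_i=r_k^2/r_i^2$, so that $\kappa_i\le1$ for $i\le k$ and $\kappa_k=1$. Call a real polynomial \emph{simple} if it has the form $H=p(\ell_1,\dots,\ell_k)$, where $\ell_i$ is a linear form of norm $1$ on the $i$-th plane. To it we associate the map $\chi_H$ given by
\[
(u_i,v_i)\mapsto(u_i-\kappa_i\partial_{v_i}H,\ v_i+\kappa_i\partial_{u_i}H),\qquad i\le k,
\]
and by the identity on the other planes. Its inverse is $\chi_{-H}$. After rotations of the planes we have $\ell_i=u_i$, and then $\chi_H$ is the map of Lemma \ref{egorov} (1) for
\[
P(y)=r_k^2\,p(y_1/r_1,\dots,y_k/r_k).
\]
Suppose that the coefficients of $p$ are $O(1/\eta)$. Since $r_i\ge r_k\ge1$ for $i\le k$, the derivatives of $P$ of order at least $2$ are $O(1/\eta)$ for $|(u,v)|\le1$. Hence a bounded product of elementary operators carries any subset of this unit ball into a neighborhood of its image under $\chi_H$. In the coordinates $(u,v)$ the width of this neighborhood is
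\begin{equation}\label{spread}
O\big(L/(\eta r_\mu)\big)=O(\rho_l\eta^{-5}),\qquad\text{and}\qquad\rho_l\eta^{-5}\le\eta .
\end{equation}

\emph{The linear part.} The linear part of $g$ has the form $v_k-b_ku_k-\sum_{i<k}b_i\ell_i$ with $b_i=O(1/\eta)$. It equals $v_k\circ\chi_1$, where $\chi_1=\chi_H$ for the simple polynomial
\[
H=-\tfrac12b_ku_k^2-u_k\sum_{i<k}b_i\ell_i .
\]
The linear maps $\chi_1^{\pm1}$ have norm $O(1/\eta)$. Thus $\chi_1$ maps \eqref{piece2} into a ball of radius $O(\eta)$. Moreover $g\circ\chi_1^{-1}-v_k$ has only terms of degree $s\ge2$, with coefficients $O(\eta^{2s-4})=O(1)$.

\emph{The higher order terms.} Let $g'$ be a polynomial on the first $k$ planes with bounded degree and coefficients. Suppose that $g'=v_k+g_s$ modulo terms of degree greater than $s$, where $g_s$ is homogeneous of degree $s\ge2$. Let $H=\int_0^{u_k}g_s\,du_k$. The binary forms of a given degree are spanned by powers of linear forms. Hence $H$ is a sum of boundedly many simple homogeneous polynomials of degree $s+1$ with bounded coefficients. Let $\chi$ be the composition of the corresponding shears. It differs from the identity by terms of degree at least $s$. Since $2s-1>s$, we have $v_k\circ\chi=v_k+g_s$ modulo terms of degree greater than $s$. Thus $g'\circ\chi^{-1}-v_k$ has only terms of degree greater than $s$.

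We start from $g'=g\circ\chi_1^{-1}$ and carry out this step for $2\le s\le1/\theta$. We obtain a composition $\chi_2$ of boundedly many shears with bounded coefficients such that, on the set \eqref{piece2},
\[
|\chi_2\circ\chi_1|\lesssim\eta,\qquad|v_k\circ\chi_2\circ\chi_1|\le|g|+C\eta^{1/\theta}\lesssim\rho_l\eta^{-5}.
\]

\emph{Conclusion.} The shears in $\chi_2$ have bounded Lipschitz constants on the unit ball, so the errors \eqref{spread} add up to $O(\rho_l\eta^{-5})$. Therefore the product of the corresponding unitary operators carries the piece into the set where
\[
|y_i|,|\xi_i|\le C\eta^5R_i\quad(1\le i\le\mu),\qquad|\xi_k|\le C\rho_l\eta^{-1}R_k\le\rho_l^{1/2}R_k .
\]
Finally apply Lemma \ref{egorov} (2) in the $k$-th plane with $A=\rho_l^{-1/4}$. Since $AL\le\rho_l^{3/4}R_i$ for all $i$, we arrive in a set where $|y_k|,|\xi_k|\le2\rho_l^{1/4}R_k\le\rho_l^{1/5}R_k$, and where $|y_i|,|\xi_i|\le R_i$ for $i\ne k$. All parameters used are bounded by a fixed power of $R$.
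\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
We use induction on $\nu$, the case $\nu=0$ being trivial. Factors with $\nu_j=0$ may be discarded. Put
\[
\theta=\frac\epsilon{60\nu},\qquad\delta=\frac{\epsilon\theta^{2\nu}}{10},\qquad\epsilon_1=\epsilon\delta .
\]
These numbers do not depend on $d$. By a second induction, on $t=0,1,2,\dots$, we prove the following claim. For every $d$ there is $D$ such that
\begin{equation}\label{claim}
\|K\|_\Omega\lesssim R^{2\epsilon+t\epsilon_1}v^\epsilon A_D(K)+O(R^{-\infty})
\end{equation}
whenever $K$ has degree at most $d$ and $\Omega$ is a box with radii $R_i\in[1,R]$ and $v=\prod R_i\le R^{t\delta}$.

Suppose first that some $R_i\le R^\epsilon$, as is always the case for $t=0$. Let the $i$-th plane belong to the $j$-th factor, and denote its points by $\zeta$. For $V^*F\in\calH(\Omega_j)$ we have
\[
V^*F=(2\pi)^{-1/2}\int\varphi_\zeta\otimes V^*\big(F(\zeta,\cdot)\big)\,d\zeta,\qquad\int\|F(\zeta,\cdot)\|\,d\zeta\le2R^\epsilon .
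\]
The function $K_\zeta=\int K\overline{\varphi_\zeta(y_i)}\,dy_i$ of $\nu-1$ variables is holonomic of bounded degree by Proposition \ref{closure}. Also $\|K_\zeta\|\le1$ and $A_D(K_\zeta)\le A_{D+2}(K)$. So \eqref{claim} follows from the proposition for $\nu-1$.

Suppose next that all $R_i>R^\epsilon$. We apply Lemma \ref{walls}, and then Lemma \ref{straight} to the factor containing the wall. This gives
\[
\|K\|_\Omega\lesssim R^{\epsilon_1}\sup\rho_l^{-12\nu\theta}\|UK\|_{\Omega''}+O(R^{-\infty}).
\]
In the supremum, $U\in\calU(D_2,R)$ acts on one factor, and $\Omega''$ is a box with radii in $[1,R]$ whose product is $\rho_l^{1/5}v\le R^{(t-1)\delta}$. The function $UK$ is holonomic of bounded degree, and $A_D(UK)\le A_{D+D_2}(K)$. We can thus apply \eqref{claim} for $t-1$. Since $12\nu\theta=\epsilon/5$, the powers of $\rho_l$ cancel, and we get \eqref{claim} for $t$.

For $t=\lceil\nu/\delta\rceil$ the claim gives the proposition with $(2\nu+3)\epsilon$ in place of $\epsilon$.
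\end{proof}

\subsection{Proof of Theorem \ref{main3}}

We may assume that $\lambda$ is large and $\|f_j\|=1$. Let $G_j$ be the multiple of $e^{-\lambda^{2M}|y_j|^2}$ with integral $1$. By the assumption on $\widehat{f_j}$, we have $f_j=G_j*g_j$ with $\|g_j\|\le2$. For $b\in\R^N$ put $\omega_b(x)=e^{-\lambda^{2\epsilon}|x-b|^2}$, and let $\Lambda^b$ be the form \eqref{form} with amplitude $a\omega_b$. Then $\Lambda_\lambda=c\lambda^{N\epsilon}\int\Lambda^b\,db$, and
\begin{gather*}
\Lambda^b(f_1,\dots,f_J)=\int K^b(y)\prod_jg_j(y_j)\,dy,\\
K^b(y)=\int e^{i\lambda\phi(x)}a(x)\omega_b(x)\prod_jG_j(y_j-\pi_j(x))\,dx .
\end{gather*}
We have
\begin{equation}\label{KSk}
\|K^b\|_{\calS_k}\le C_k\lambda^{M(k+\nu)}\sup_{\supp a}\omega_b .
\end{equation}
Thus the $b$ with $\dist(b,\supp a)>\lambda^{-\epsilon/2}$ contribute $O(\lambda^{-\infty})$. Fix one of the other $b$, and let $R=\lambda^{M+1}$. By \eqref{KSk} and \eqref{moment}, the norm of $VK^b$ outside $[-R,R]^{2\nu}$ is $O(\lambda^{-\infty})$. Hence
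\[
|\Lambda^b(f_1,\dots,f_J)|\lesssim\|K^b\|_{[-R,R]^{2\nu}}+O(\lambda^{-\infty}).
\]

Let $M_1$ be large. Define $\widetilde K^b$ by replacing $\phi$, $a$ and $\pi_j$ by their Taylor polynomials of degree $p$ at $b$, and integrating over $\R^N$. For $|x-b|\le\lambda^{-\epsilon/2}$ the two integrands differ in $L^2_y$ by $O(\lambda^{C-p\epsilon/2})$, with $C$ independent of $p$. The other $x$ contribute $O(\lambda^{-\infty})$ to both integrals. So $\|K^b-\widetilde K^b\|\lesssim\lambda^{-M_1-\epsilon}$ for a suitable $p$.

The integrand of $\widetilde K^b$ is a Schwartz function of $(x,y)$ of the form $qe^P$. By Proposition \ref{closure}, $\widetilde K^b$ is holonomic, with degree bounded in terms of $p$ and the dimensions. We apply Proposition \ref{key} to it and return to $K^b$. This gives
\[
|\Lambda^b(f_1,\dots,f_J)|\lesssim\lambda^\epsilon A_D(K^b)+\lambda^{-M_1}.
\]
Next we apply Proposition \ref{tochirp} to each of the $J$ factors in turn. Pairing the other variables with unit vectors does not increase the $\calS_k$ norm, so the errors are controlled by \eqref{KSk}. We obtain
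\[
A_D(K^b)\lesssim\lambda^\epsilon\sup|\Lambda^b(G_1*c_1,\dots,G_J*c_J)|+\lambda^{-M_1-\epsilon},
\]
where the $c_j$ are chirps of complexity at most $D'$. Since $G_j*c_j$ is an average of translates of $c_j$, the supremum is at most $[\Lambda^b]_{D'}$.

It remains to remove $\omega_b$. Since $\pi$ is an injective immersion, there is a smooth map $r:\R^\nu\to\R^N$ with $r(\pi(x))=x$ on $\supp a$. Multiplying $\omega_b\circ r$ by a fixed cutoff function, we get $w\in C_c^\infty(\R^\nu)$ such that $\omega_b=w\circ\pi$ on $\supp a$ and $\|\widehat w\|_{L^1}\lesssim\lambda^{(\nu+1)\epsilon}$. We expand $w$ by Fourier inversion and absorb the exponentials into the chirps. This gives $[\Lambda^b]_{D'}\lesssim\lambda^{(\nu+1)\epsilon}[\Lambda_\lambda]_{D''}$. Integration in $b$ proves the theorem with $(N+\nu+3)\epsilon$ in place of $\epsilon$. \qed

\subsection{Proof of Theorem \ref{main1}}

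We first treat a single scale.

\begin{prop}\label{single}
Let $\phi$ and $a$ be as in \eqref{form} with $N=2n$, and let $\sigma(\xi)=e^{i\lambda\phi(\xi/\lambda)}a(\xi/\lambda)$, $\lambda\ge1$. For $\epsilon>0$ and $M\ge1$ there is $D=D(n,\epsilon,M)$ such that
\[
\|T_\sigma\|_{L^2\times L^2\to(L^2,\ell^1)}\lesssim\lambda^\epsilon[\Lambda_\sigma]_D+\lambda^{-M},
\]
with the same uniformity as in Theorem \ref{main3}.
\end{prop}

\begin{proof}
Take $\pi(\xi)=(\xi_1+\xi_2,\xi_1,\xi_2)$ in \eqref{form}. With $\widetilde F=\lambda^{n/2}F(\lambda\,\cdot)$ we have
\begin{equation}\label{scale}
\Lambda_\sigma(F_0,F_1,F_2)=\lambda^{n/2}\Lambda_\lambda(\widetilde F_0,\widetilde F_1,\widetilde F_2).
\end{equation}
Let $\epsilon<1$, and for $k\in\Z^n$ let $B_k$ be the ball with center $k$ and radius $2n\lambda^\epsilon$. If $f_0,f_1,f_2$ are supported in $B_0$, then their rescaled Fourier transforms have spectrum in a ball of radius $O(\lambda^2)$. Theorem \ref{main3}, with a larger $M$, gives
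\[
\Big|\int T_\sigma(f_1,f_2)f_0\,dx\Big|\lesssim A\,\|f_0\|\|f_1\|\|f_2\|,\qquad A=\lambda^\epsilon[\Lambda_\sigma]_D+\lambda^{-M-n}.
\]
(For bounded $\lambda$ this follows from Young's inequality.) By translation invariance the same holds for every $B_k$.

The derivatives of $\sigma$ are bounded uniformly in $\lambda$, so $|\calF^{-1}\sigma(y)|\le C_p\lambda^{2n}\langle y\rangle^{-p}$ for all $p$. Splitting $f_1$ and $f_2$ into their parts inside and outside $B_k$, we get
\[
\|T_\sigma(f_1,f_2)\|_{L^2(k+[0,1)^n)}\lesssim A\prod_{j=1}^2\|f_j\|_{L^2(B_k)}+\lambda^{-M}\prod_{j=1}^2\|\langle\cdot-k\rangle^{-n}f_j\|.
\]
We sum over $k$ by the Cauchy--Schwarz inequality. The balls overlap $O(\lambda^{n\epsilon})$ times, so the result follows with $(n+1)\epsilon$ in place of $\epsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
The implication (1)$\Rightarrow$(2) holds because $(L^2,\ell^1)\subset L^2$, and (2)$\Rightarrow$(3) holds by Plancherel's theorem.

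Assume (3), and let $0<\epsilon<1$. Let $\{\beta_k\}_{k\ge0}$ be a Littlewood--Paley partition of unity on $\R^{2n}$, and put $\lambda=2^k$. The function $\langle\xi\rangle^{-\epsilon}\beta_k$ is the Fourier transform of a function of $L^1$ norm $O(\lambda^{-\epsilon})$. Since linear phases can be absorbed into chirps, (3) gives $[\Lambda_{\beta_k\sigma_{2\epsilon}}]_D\le C_D\lambda^{-\epsilon}$. By \eqref{symb}, Proposition \ref{single} applies to $\beta_k\sigma_{2\epsilon}$ uniformly in $k$, and shows that its operator has norm $O(\lambda^{-\epsilon/2})$ from $L^2\times L^2$ to $(L^2,\ell^1)$. Summing over $k$ gives (1).
\end{proof}

\subsection{Sublevel sets and the proof of Theorem \ref{main2}}

In the setting of \eqref{form}, let $S\subset\calX$ be compact and let $\gamma\ge0$. Consider the estimate
\begin{equation}\label{sub}
\Big|\Big\{x\in S\cap\bigcap_j\pi_j^{-1}E_j:\ \Big|\phi(x)-\sum_j\psi_j(\pi_j(x))\Big|\le\delta\Big\}\Big|\le C_D\,\delta^\gamma\prod_j|E_j|^{1/2},
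\end{equation}
required for all $D$, all $E_j,\psi_j$ defining chirps of complexity at most $D$, and $0<\delta\le1$. Part (2) of the next theorem is the standard passage from oscillatory integrals to sublevel sets. Part (1) is its converse.

\begin{thm}\label{sublevel}
Suppose that the maps $\pi_j$ are polynomial.
\begin{enumerate}
\item If \eqref{sub} holds and $a$ is supported in the interior of $S$, then $[\Lambda_\lambda]_D\lesssim\lambda^{\epsilon-\gamma}$ for all $D$, $\epsilon>0$ and $\lambda\ge1$, uniformly for $a$ in bounded subsets of $C_c^\infty(\operatorname{int}S)$. Consequently
\[
|\Lambda_\lambda(f_1,\dots,f_J)|\lesssim\lambda^{\epsilon-\gamma}\prod_j\|f_j\|
\]
for all $f_j$ as in Theorem \ref{main3}.
\item If $\gamma<1$, $a\ge\one_S$, and $[\Lambda_\lambda]_D\le C_D\lambda^{-\gamma}$ for all $D$ and $\lambda>0$, then \eqref{sub} holds.
\end{enumerate}
\end{thm}

\begin{proof}
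(1) Let $c_j=|E_j|^{-1/2}\one_{E_j}e^{i\psi_j}$. Using \eqref{sub} with $\delta=1$ and boundedly many constant functions, we see that $\int_S\prod|c_j\circ\pi_j|\lesssim1$. We may thus assume that $\lambda$ is large. Cover $\supp a$ by $O(\lambda^{N\epsilon})$ disjoint cubes of side $\lambda^{-\epsilon}$ contained in $S$. On each cube replace $\phi$ and $a$ by Taylor polynomials $\widetilde\phi$ and $\widetilde a$ with errors at most $\lambda^{-\gamma-1}$. This changes $\Lambda_\lambda(c_1,\dots,c_J)$ by $O(\lambda^{-\gamma})$.

Write the positive and negative parts of $\operatorname{Re}\widetilde a$ and $\operatorname{Im}\widetilde a$ as integrals of indicator functions of their superlevel sets, and apply (C) to $\Theta=\lambda\widetilde\phi+\sum\psi_j\circ\pi_j$. Each set $\{|\Theta-t|\le1\}$ is contained in a set as in \eqref{sub} with $\delta=2/\lambda$. So each cube contributes $O(\lambda^{-\gamma})$. This proves the first assertion, and Theorem \ref{main3} gives the second.

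(2) Take $\omega\in\calS(\R)$ with $\omega\ge\one_{[-1,1]}$, and put $\Theta=\phi-\sum\psi_j\circ\pi_j$. The left side of \eqref{sub} is at most
\[
\int a\,\omega(\Theta/\delta)\prod_j\one_{E_j}\circ\pi_j\,dx\lesssim\prod_j|E_j|^{1/2}\int|\widehat\omega(t)|\,|t/\delta|^{-\gamma}dt,
\]
by Fourier inversion, negative $t$ being handled by conjugation. The last integral is $O(\delta^\gamma)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
By homogeneity, the annulus in the definition of $\gamma(\phi)$ may be replaced by any larger compact annulus. Young's inequality gives $\gamma(\phi)\ge0$. Taking large balls for the $E_j$, $\psi_1=\psi_2=0$, and a suitable constant for $\psi_0$, we see that $\gamma(\phi)\le1$.

Let $\Lambda_\lambda$ be the convolution form with phase $\phi$ and with a nonnegative amplitude $\beta\in C_c^\infty(\R^{2n}\setminus\{0\})$ that equals $1$ for $1\le|\xi|\le2$. Let $m<m(\phi)$, and take $a=|\xi|^m$ away from a small neighborhood of $0$. The function $|\xi|^{-m}\beta(\xi/\lambda)$ is the Fourier transform of a function of $L^1$ norm $O(\lambda^{-m})$. By \eqref{scale}, the norm of $\Lambda_\lambda$ on $L^2\times L^2\times L^2$ is therefore $O(\lambda^{-m-n/2})$ for $\lambda\ge1$. It is $O(1)$ for all $\lambda$. Theorem \ref{sublevel} (2) now gives
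\[
\gamma(\phi)\ge\min\{m(\phi)+n/2,\,1\}.
\]
Testing on balls of radius comparable to $c\lambda^{-1/2}$, with $c$ small and with linear phases that cancel the linear part of $\lambda\phi$, shows that this norm is $\gtrsim\lambda^{-n/4}$. Hence $m(\phi)\le-n/4$.

Conversely, let $m\le0$ and $m<\gamma(\phi)-n/2$, and let $\sigma=e^{i\phi}a$ with $a$ as in the definition of $m(\phi)$. By \eqref{scale} and Theorem \ref{sublevel} (1),
\[
[\Lambda_{\beta_k\sigma}]_D\lesssim2^{k(m+n/2-\gamma(\phi)+\epsilon)} .
\]
This is summable for small $\epsilon$, and the same holds for each $\sigma_\epsilon$. So condition (3) of Theorem \ref{main1} holds; we may modify $\phi$ near $0$ to meet \eqref{symb}. Since $m(\phi)<0$, it follows that $m(\phi)\ge\gamma(\phi)-n/2$. This proves the first formula. If $n\le4$, then $m(\phi)+n/2\le n/4\le1$, and the second follows.
\end{proof}

\section{Sharpness of the theorems}\label{secsharp}

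\subsection{The assumption on the symbol}

Theorem \ref{main1} does not extend to all of $BS^m_{0,0}$, so a structural assumption such as \eqref{symb} is needed.

\begin{prop}
Let $n=1$ and $-1/2<m<-7/15$. There is $\sigma\in BS^m_{0,0}$ that satisfies condition $(3)$ of Theorem \ref{main1} but not condition $(2)$.
\end{prop}

\begin{proof}
Let $r_k=\pm1$ be the Rudin--Shapiro sequence \cite{Ru}, and let $u(t)=\sum_{k\ge0}r_k\beta(t-k)$ with $0\ne\beta\in C_c^\infty((0,1))$. Splitting into dyadic blocks, we have $|\int_Iu(t)e^{ist}dt|\lesssim|I|^{1/2}$ for all intervals $I$ and all $s\in\R$. Put $\sigma(\xi)=\langle\xi\rangle^mu(\xi_1)$. Testing on $\one_{[2\lambda,4\lambda]}$, $\overline u\one_{[\lambda,2\lambda]}$ and $\one_{[\lambda,2\lambda]}$ shows that the norm of $\Lambda_{\sigma_\epsilon}$ is $\gtrsim\lambda^{m-\epsilon+1/2}$. Hence (2) fails.

We claim that $|\int_Eue^{i\psi}|\le C_D\lambda^{9/10}$ if $E\subset[-4\lambda,4\lambda]$ and $\psi$ have complexity at most $D$. We may assume that $E$ is an interval on which $\psi$ is $C^2$ and $\psi'$ is monotone. The part where $|\psi'|\ge\lambda^{1/5}$ contributes $O(\lambda^{4/5})$, by integration by parts. The rest can be divided into $O(\lambda^{4/5})$ intervals of length at most $\lambda^{1/5}$ on which $\psi'$ varies by at most $\lambda^{-2/5}$. On each of them $\psi$ is affine up to an error $\lambda^{-1/5}$, so the integral is $O(\lambda^{1/10})$. This proves the claim.

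Now test the symbol $u(\xi_1)\beta_k(\xi)$, $\lambda=2^k$, on chirps. We may assume that $E_j\subset[-4\lambda,4\lambda]$, and then remove $\beta_k$ by Fourier inversion. Put $\ell=\min|E_j|$. Young's inequality gives the bound $O(\ell^{1/2})$. The claim, applied for fixed $\xi_2$, gives the bound $O(\lambda^{7/5}/\ell)$. The smaller of the two is $O(\lambda^{7/15})$. Summing over $k$ with the weight $\lambda^m$, we obtain (3).
\end{proof}

\subsection{The target space and the bound $\gamma\le1$}

The conditions of Theorem \ref{main1} imply boundedness into $L^r$ for $1\le r\le2$. They are not necessary for boundedness into $L^1$, as the symbol $\sigma=1$ shows. We do not characterize the boundedness into $L^r$ with $r<2$.

Sublevel sets cannot detect decay faster than $\lambda^{-1}$, since \eqref{sub} fails for every $\gamma>1$ when $|S|>0$. Faster decay does occur. If $n$ is even and $\phi(\xi_1,\xi_2)$ is the symplectic form on $\R^n$, then the convolution form is a localized twisted convolution and has norm $O(\lambda^{-n/4})$; see \cite[Chapter 1]{Fo}. For $n\ge6$ this rate is out of reach of Theorem \ref{sublevel}, while Theorem \ref{main3} still applies.

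\end{document}
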